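\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{times}

\newcommand{\rz}{\mathbb{R}}
\newcommand{\co}{C^\infty_0}
\newcommand{\I}{\mathrm{i}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\WF}{\mathrm{WF}_a}
\newcommand{\SO}{\mathrm{SO}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}

\begin{document}

\title{On Wick Rotation and the Hartle--Hawking State of Linearized Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We construct a Hartle--Hawking state for linearized gravity. It is a positive,
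gauge invariant Hadamard state on the whole Kruskal spacetime, invariant under
the Killing flow and thermal at the Hawking temperature outside the black hole.
We also show that linearized gravity has an analytic Hadamard state on every
real analytic globally hyperbolic Einstein spacetime, with no condition at
spatial infinity. Both states come from Wick rotation. Positivity is obtained
from a fundamental symmetry of the Krein space of metric perturbations, whose
negative eigenspace can be gauged away by solving a coercive boundary value
problem.
\end{abstract}

{\small \bf Mathematics Subject Classification (2020):} 81T20, 83C45, 83C57,
46C20, 35A18

\section{Introduction}

By the theorem of Osterwalder and Schrader, a quantum field on Minkowski space
can be recovered from reflection positive Euclidean correlation functions. On
curved spacetimes the passage to imaginary time is still the main source of
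distinguished states. It has a global and a local form. The global form goes
back to Hartle and Hawking \cite{HH} and Israel \cite{Is}. They proposed a state
on the Kruskal spacetime which is stationary, regular across the horizons and
thermal in the exterior. For scalar fields its uniqueness was studied by Kay and
Wald \cite{KW}, and its existence as a Hadamard state was proved by Sanders
\cite{Sa} (see also \cite{G1}). The local form is due to G\'erard and Wrochna
\cite{GW2}, who rotated the Klein--Gordon equation near an analytic Cauchy
surface and obtained analytic Hadamard states. Analyticity of a state is the
hypothesis behind the Reeh--Schlieder theorem \cite{SVW} and the timelike tube
theorem \cite{SW} on curved spacetimes. It is destroyed by the cutoffs and
deformations with which ordinary Hadamard states are built.

For the gravitational field both problems have, to our knowledge, remained open.
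The action is indefinite even after Wick rotation \cite{GHP}, and on the
Euclidean Schwarzschild manifold it has a negative transverse traceless mode
\cite{GPY}. Mode sums for thermal gravitons have been used since \cite{CCH},
without a proof that there is a state of the metric perturbation which is
Hadamard across the horizons. The local rotation was carried out by G\'erard,
Murro and Wrochna \cite{GMW}. Their two-point functions are gauge invariant and
positive only up to smoothing errors. True states were later found by
pseudodifferential gauge fixing, for compact Cauchy surfaces by G\'erard
\cite{G2} and in the asymptotically flat case by G\'erard, Molodyk and Wrochna
\cite{GMoW}. These are existence theorems for the $C^\infty$ Hadamard condition,
not for analytic or thermal states. De Sitter space is treated in \cite{GW3},
and a survey can be found in \cite{Sch}.

In this paper we solve both problems (Theorems \ref{local} and \ref{hh}). The
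starting point is an idea which Strohmaier \cite{St} used in noncommutative
geometry. Fields on a semi-Riemannian manifold form a Krein space, a spacelike
reflection induces a fundamental symmetry $\J$ of this space, and $\J$ carries
out a Wick rotation after which elliptic methods apply. For metric
perturbations $\J$ must also reverse the trace. It then does two things. First,
it makes the Euclidean action coercive, but only for an inner product which is
not the physical one; a positivity of this kind appears in \cite{GMW}. Second,
its negative eigenspace has the same rank as the bundle of gauge parameters. We
remove the component in this eigenspace along the Cauchy surface, and then the
two inner products agree. This gauge condition is modelled on the microlocal
synchronous gauge of \cite{G2}. We impose it exactly, by means of a coercive
oblique derivative problem in the Euclidean region. On a general background the
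errors which remain are analytic, and we can cancel them. On the black hole
there are no errors for angular momentum $\ell\geq2$, and the modes $\ell\leq1$
carry only conserved charges.

Sections 2 and 3 collect what we need about linearized gravity and analytic
regularity, and section 4 sets up the Wick rotation. The two theorems are proved
in sections 5 and 6.

\section{Linearized gravity}

Let $(M,g)$ be a connected real analytic globally hyperbolic spacetime of
dimension $n\geq3$ and signature $(-,+,\ldots,+)$, with
$\mathrm{Ric}=\kappa g$. We fix an analytic spacelike Cauchy surface $\Sigma$,
with future unit normal $\nu$ and induced metric $h$. Such a surface always
exists. By \cite{BS} there is a smooth function $t$ with $dt(v)\geq|v|$ for all
future causal $v$, in a complete Riemannian metric, and one takes a level set of
an analytic approximation of $t$ in the Whitney $C^1$ topology.

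We use the formulation of \cite{FH,HS,GW1}. Let $V_0$ and $V_1$ be the
complexified bundles of one-forms and of symmetric two-tensors, with the
bilinear forms
\begin{gather*}
 [w,w']=w^aw'_a,\qquad
 [u,u']=\tfrac12u^{ab}u'_{ab}-\tfrac14(\tr u)(\tr u').
\end{gather*}
The hermitian forms $(u,u')=[\bar u,u']$ are indefinite. Put
\begin{gather*}
 (Kw)_{ab}=\nabla_aw_b+\nabla_bw_a,\qquad
 (K^+u)_b=-\nabla^au_{ab}+\tfrac12\nabla_b\tr u,\\
 D_j=-\nabla^a\nabla_a+W_j,\qquad W_0=-\kappa,\qquad W_1=-2\mathring R,
\end{gather*}
where $(\mathring Ru)_{ab}=R_{acbd}u^{cd}$ and $\mathring Rg=\mathrm{Ric}$. Then
$K^+$ is the formal adjoint of $K$, the $D_j$ are formally selfadjoint,
$K^+K=D_0$ and $D_1K=KD_0$. The linearized Einstein operator is $P=D_1-KK^+$. By
a solution we always mean a solution of $D_ju=0$, and we often drop the index.

A solution is determined by its Cauchy data
$\rho u=(u,\nabla_\nu u)|_\Sigma$. Let $\C_j$ be the space of smooth compactly
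supported data, and define
\begin{gather*}
 \sigma(f,f')=\int_\Sigma[f_0,f_1']-[f_1,f_0'],\qquad
 q(f,f')=\I\sigma(\bar f,f')
\end{gather*}
whenever one argument has compact support. If $G$ is the retarded minus the
advanced propagator, then $\int_M[F,u]=-\sigma(\rho GF,\rho u)$ for test
sections $F$ and solutions $u$. On Cauchy data $K$ and $K^+$ act as differential
operators $K_\Sigma$ and $K_\Sigma^+$. They are adjoint for $q$, and
$K_\Sigma^+K_\Sigma=0$. We write
\begin{gather*}
 Z=\C_1\cap\ker K_\Sigma^+,\qquad N=K_\Sigma\C_0\subset Z.
\end{gather*}
The algebra of observables is generated by symbols $\Phi(F)$, linear in the test
tensors $F$ with $K^+F=0$. The relations are $\Phi(F)^*=\Phi(\bar F)$,
$\Phi\circ P=0$ and
$\Phi(F)^*\Phi(F')-\Phi(F')\Phi(F)^*=q(\rho GF,\rho GF')$.

Let $\mathcal N^+$ be the set of non-zero null covectors which are negative on
future timelike vectors, and let $\WF$ denote the analytic wavefront set.

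\begin{definition}\label{state}
 An analytic Hadamard state is a continuous hermitian form $\lambda$ on $\C_1$
 with the following properties.
 \begin{itemize}
  \item[(C)] $\lambda(f,f)-\lambda(\bar f,\bar f)=q(f,f)$ for all $f\in\C_1$.
  \item[(G)] $\lambda(f,k)=0$ for $f\in Z$ and $k\in N$.
  \item[(P)] $\lambda(f,f)\geq0$ for $f\in Z$.
  \item[(H)] Define $\Lambda$ by
  $\int_M(F,\Lambda F')=\lambda(\rho GF,\rho GF')$. If $(p,\xi;p',\xi')$ lies in
  the analytic wavefront set of its kernel, then $\xi\in\mathcal N^+$ or
  $\xi=0$.
 \end{itemize}
\end{definition}

The map $\rho G$ sends $\ker K^+$ into $Z$ and the range of $P$ into $N$. By (C),
(G) and (P), $\Lambda$ is therefore the two-point function of a quasifree state
on the algebra of observables. By (H) and hermiticity, $\WF(\Lambda)$ and
$\WF(\bar\Lambda)$ are disjoint. Since $\Lambda-\bar\Lambda=-\I G$, the set
$\WF(\Lambda)$ is exactly the positive frequency half of $\WF(G)$. The same
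argument applies to the smooth wavefront set and gives the usual Hadamard
condition.

\section{Analytic regularity}

We use the standard local estimates for elliptic boundary value problems, the
Cauchy--Kovalevskaya theorem, and the following results.

\begin{theorem}\label{known}
 Let all manifolds, bundles and coefficients be real analytic.
 \begin{itemize}
  \item[(a)] {\rm(\cite{Mo}, Ch.~6)} Solutions of an elliptic system with
  analytic right hand side are analytic. This holds up to the boundary for
  analytic boundary conditions which satisfy the complementing condition.
  \item[(b)] {\rm(\cite{Ma})} An elliptic operator on a connected non-compact
  manifold is surjective on smooth sections.
  \item[(c)] {\rm(\cite{KS})} Let $Du=0$, where $D$ has a real scalar principal
  symbol. Then $\WF(u)$ lies in the characteristic set, and it is invariant under
  the Hamilton flow wherever this flow is not radial.
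  \item[(d)] {\rm(\cite{Sj})} For a compactly supported distribution $u$, the
  point $(x_0,\xi_0)$ is outside $\WF(u)$ if and only if
  $\int e^{-\I\mu\xi\cdot x-\mu(x-x')^2}u(x)dx$ decays exponentially as
  $\mu\to\infty$, uniformly for $(x',\xi)$ near $(x_0,\xi_0)$.
  \item[(e)] {\rm(\cite{BoS})} A weakly analytic function with values in a
  Hilbert space is analytic.
 \end{itemize}
\end{theorem}

\begin{definition}
 A seminorm $b$ on $\C_j$ is called analytic if $b(f)=\|\Psi f\|$ for a
 continuous linear map $\Psi$ into a Hilbert space, such that each functional
 $\langle\psi,\Psi\,\cdot\,\rangle$ is integration against an analytic section.
\end{definition}

By the closed graph theorem and (e), $\Psi$ is then integration against an
analytic section with values in the Hilbert space. Finitely many analytic
seminorms are dominated by a single one, which can be taken invariant under
complex conjugation.

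\begin{lem}\label{harmless}
 Adding to $\lambda$ a hermitian form which is bounded by the square of an
 analytic seminorm changes $\Lambda$ by an analytic kernel.
\end{lem}
\begin{proof}
 The functional $F\mapsto\langle\psi,\Psi\rho GF\rangle$ is given by a solution
 with analytic Cauchy data. This solution is analytic near $\Sigma$, and hence on
 $M$ by (c). So $\Psi\rho G$ is given by an analytic vector valued section $U$
 on $M$. The change of the kernel is $\langle U(p),AU(p')\rangle$ with a bounded
 operator $A$.
\end{proof}

\section{Fundamental symmetries and Wick rotation}

\subsection{The fundamental symmetry}

Near $\Sigma$ we use Gaussian coordinates, $g=-dt^2+h_t$, and identify the
fibres of $V_j$ by parallel transport along $\partial_t$. Then $[\cdot,\cdot]$
does not depend on $t$, and
\begin{gather*}
 D_j=\partial_t^2+\theta\partial_t+A_j(t),
\end{gather*}
where $\theta$ is a function and $A_j(t)$ is an operator on $\Sigma$ with
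principal symbol $|\eta|^2_{h_t}$.

Let $\mathsf r$ be the spacelike reflection which reverses $\nu$ and fixes
$T\Sigma$. It acts on tensors. We define
\begin{gather*}
 \J w=\mathsf rw\quad\textrm{on }V_0,\qquad
 \J u=\mathsf r\big(u-\tfrac2n(\tr u)g\big)\quad\textrm{on }V_1.
\end{gather*}
The negative eigenspace of $\J$ in $V_1$ is spanned by $g$ and by the tensors
with one normal and one tangential index. Since $(g,g)<0$, the form
$\langle u,u'\rangle=(\J u,u')$ is positive definite on both bundles. In other
words, $\J$ is a fundamental symmetry. Split one-forms as $w=(w(\nu),w|_{T\Sigma})$
and define $\varpi:V_1\to V_0$ by
\begin{gather*}
 \varpi u=\big(-\tfrac12\tr u,\;u(\nu,\cdot)|_{T\Sigma}\big).
\end{gather*}
Then $\varpi u=0$ if and only if $\J u=u$. On Cauchy data $\varpi$ acts
componentwise.

\begin{lem}\label{gauge}
 On $\Sigma$ we have $\varpi Kw=\partial_tw+Bw$. Here $B$ is the sum of
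 \begin{gather*}
  B_0(w',w'')=(d^*w'',dw'),
 \end{gather*}
 which is symmetric for $\langle\cdot,\cdot\rangle$, and of a term of order zero
 which is linear in the second fundamental form $\mathrm{II}$. Let
 $S=\varpi K_\Sigma$. The equation $S\omega=\phi$ is equivalent to
 \begin{gather}\label{S}
  L\omega_0=(B-\theta)\phi_0-\phi_1,\qquad\omega_1=\phi_0-B\omega_0,
 \end{gather}
 where $L$ is a second order elliptic operator with analytic coefficients.
\end{lem}
\begin{proof}
 The two components of $\varpi Kw$ are
 $(\nabla_\nu w)(\nu)-h^{ij}\nabla_iw_j$ and $\nabla_\nu w_i+(\nabla_iw)(\nu)$.
 This is the first claim, and it holds on each slice $t=\mathrm{const}$. We
 differentiate it in $t$, use $D_0w=0$ and eliminate $\omega_1$. The result is
 (\ref{S}) with $L=A_0+(B-\theta)B-\partial_tB$. The principal symbol of $L$ is
 $|\eta|^2$ plus the square of a hermitian matrix.
\end{proof}

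\subsection{Euclidean domains}

All coefficients extend holomorphically in $t$. Putting $t=-\I s$ we obtain
operators on a neighbourhood of $\Sigma$ in $\rz_s\times\Sigma$, for which we
keep the same letters. The $D_j$ are now elliptic, and all operators commute
with $\Theta u(s)=\overline{u(-s)}$. Solutions on the side $\pm s>0$ will always
be smooth up to $\Sigma$. Their Cauchy data are
$\rho^\pm u=(u,\I\partial_su)|_{s=\pm0}$. The identities
$\rho^\pm K=K_\Sigma\rho^\pm$ and $\rho^\pm K^+=K^+_\Sigma\rho^\pm$ on solutions
remain true, since they involve only Taylor series at $\Sigma$. The action of
the side $\pm s>0$ is the symmetric bilinear form
\begin{gather*}
 \beta^\pm(v,u)=\int_{\pm s>0}\Big([\partial_sv,\partial_su]
 +h_t^{ab}[\nabla^t_av,\nabla^t_bu]+[v,Wu]\Big)\,d\mathrm v,
\end{gather*}
where $\nabla^t$ is the tangential part of the Levi-Civita connection of $g$,
$d\mathrm v=\sqrt{\det h_t}\,ds\,dx$ and $t=-\I s$.

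Suppose that these objects continue analytically to a manifold
$\Omega=\Omega^-\cup\Sigma\cup\Omega^+$, with $D_j$ elliptic and $\Theta$
exchanging the two sides. Suppose also that $\Omega$ carries a Riemannian metric,
and $V_j$ a hermitian metric extending $\langle\cdot,\cdot\rangle$ and a
connection $\nabla$ preserving both $\langle\cdot,\cdot\rangle$ and
$[\cdot,\cdot]$, all compatible with $\Theta$. Define $v^*$ by
$[v^*,u]=\langle v,u\rangle$, and put
\begin{gather*}
 Q^\pm(v,u)=\beta^\pm(v^*,u),\qquad Q=Q^+.
\end{gather*}
Let $\E$ and $\E^\pm$ be the completions of $\co(\Omega)$ and of
$\co(\Omega)|_{\Omega^\pm}$ in the norm $\|\nabla u\|_{L^2}$.

\begin{definition}
 $\Omega$ is a Euclidean domain if
 \begin{enumerate}
  \item the spaces $\E^\pm$ embed into $H^1_{\mathrm{loc}}(\Omega^\pm\cup\Sigma)$,
  \item $Q^\pm$ is bounded on $\E^\pm$, and
  $\re Q^\pm(u,u)\geq c\|\nabla u\|^2$ with $c>0$,
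  \item there are real functions $\zeta_k$, with compactly supported
  restrictions to $\Sigma$ and eventually equal to $1$ on each compact set, such
  that $\zeta_k\to1$ strongly as operators on $\E^\pm$.
 \end{enumerate}
\end{definition}

If a compact group of isometries acts, we may restrict all spaces to a sum of
isotypic components. Nothing in this section changes.

For a solution $u$, Green's formula reads
$\beta^\pm(v,u)=\mp\int_\Sigma[v,\partial_su]$. For solutions $a,u$ and a real
cutoff function $\varphi$ it gives
\begin{gather}
 Q(v,u)=-\int_\Sigma\langle v,\partial_su\rangle,\label{green1}\\
 \I\sigma(\varphi\rho^\pm a,\rho^\pm u)
  =\pm\big(\beta^\pm(\varphi a,u)-\beta^\pm(a,\varphi u)\big).\label{green2}
\end{gather}
On the right of (\ref{green2}) only terms containing $d\varphi$ survive. For
solutions on $\Omega^+$ we define, when the limit exists,
\begin{gather}\label{fq}
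 \fq(a,u)=\lim_{k}q(\zeta_k\rho^+a,\rho^+u)
 =-\lim_k\int_\Sigma\zeta_k\big(\langle\J a,\partial_su\rangle
  +\langle\partial_sa,\J u\rangle\big).
\end{gather}
Comparison with (\ref{green1}) shows why we want $\J u=u$ on $\Sigma$.

The next construction is that of the Calder\'on projectors in \cite{GW2,GMW}.

\begin{pro}\label{cald}
 For $f\in\C_j$ there is a unique pair $\T f$ of solutions in $\E^+$ and $\E^-$
 with $\rho^+\T f-\rho^-\T f=f$. For each solution $u\in\E^+$,
 \begin{gather}\label{repr}
  q(f,\rho^+u)=\fq(\T f,u).
 \end{gather}
 The form $\lambda_\Omega(f,f')=q(f,\rho^+\T f')$ is continuous and hermitian,
 and satisfies (C). If $f\in Z$, then $K^+\T f$ is a solution on all of
 $\Omega$.
\end{pro}
\begin{proof}
 By Borel's lemma there is $\phi\in\co(\Omega)$, supported as close to $\Sigma$
 as we wish, with $\rho^+\phi=f$ and $D\phi$ vanishing to infinite order on
 $\Sigma$. Let $1_+$ be the characteristic function of $\Omega^+$. By the
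 Lax--Milgram theorem there is $u_0\in\E$ with $Du_0=1_+D\phi$. It is smooth,
 and we put
 \begin{gather}\label{T}
  \T f=1_+\phi-u_0.
 \end{gather}
 If $f=0$, any pair $u$ as in the statement has $(Q^++Q^-)(\zeta_ku,u)=0$, so
 $u=0$. Formula (\ref{T}) remains true for every $\phi\in\co(\Omega)$ with data
 $f$. Hence $\T$ is continuous into $\E^\pm$, and by the closed graph theorem
 into $C^\infty(\Omega^\pm\cup\Sigma)$.

 By uniqueness $\T\bar f=-\Theta\T f$, so that
 $f=\rho^+\T f+\overline{\rho^+\T\bar f}$. By (\ref{green2}),
 $\sigma(\zeta_k\rho^+\T\bar f,\rho^+u)\to0$. This proves (\ref{repr}), and it
 follows that $\lambda_\Omega$ is hermitian. Moreover
 \begin{gather}\label{conj}
  \lambda_\Omega(\bar f,\bar f)=q(f,\rho^-\T f),
 \end{gather}
 which gives (C). Finally, the Cauchy data of $K^+\T f$ jump by $K_\Sigma^+f$.
\end{proof}

\subsection{The Hadamard condition}

For scalar fields the following result is in \cite{GW2}. We give a direct proof
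which applies to systems.

\begin{pro}\label{had}
 The form $\lambda_\Omega$ satisfies (H).
\end{pro}
\begin{proof}
 For a test section $F$, the Lorentzian solution $\Lambda F$ has the same Cauchy
 data as the Euclidean solution $-\I\T\rho GF$ on $\Omega^+$. Take analytic
 coordinates $|x|<3$ and an analytic frame around a point of $\Sigma$. We regard
 the two solutions as one function $u(t,x)$, defined for $|x|\leq2$ and $t$ in
 $\Gamma=[-\epsilon,\epsilon]\cup-\I[0,\epsilon]$. Let $\|u\|$ be its $C^1$
 norm. Choose $\chi\in\co(|x|<2)$ with $\chi=1$ for $|x|\leq1$. For
 $|\eta|\leq1$, $|x'|\leq\frac1{10}$, $\mu\geq1$ and a frame vector $e$ put
 \begin{gather*}
  \phi(x)=e^{-\I\mu\eta\cdot x-\mu(x-x')^2}e.
 \end{gather*}
 For complex $z$ let $v_z$ be the holomorphic solution with data $(0,\phi)$ at
 $t=z$. By the linear Cauchy--Kovalevskaya theorem there is $\epsilon>0$,
 independent of the data, such that $v_z$ exists for $|t|,|z|\leq\epsilon$ and
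 $|x|\leq2$. It is holomorphic in $z$, and its first jet at $(t,x)$ is bounded
 by a constant times the supremum of $|\phi|$ on the complex ball of radius
 $\frac1{10}$ about $x$. This bound is $O(e^\mu)$ everywhere and
 $O(e^{-\mu/2})$ on the support of $d\chi$.

 The function $I(z)=\sigma(\chi\rho v_z,\rho u)$ is holomorphic, and
 $|I|\leq Ce^\mu\|u\|$. For $z\in\Gamma$, Green's formula between the times $0$
 and $z$ gives
 \begin{gather}\label{I}
  I(z)=-\int\chi\,[\phi,u(z,x)]\sqrt{\det h_z}\,dx+O(e^{-\mu/2})\|u\|.
 \end{gather}
 So $|I|\leq C\|u\|$ on $\Gamma$. We apply the two constants theorem in the two
 lower quarter discs. The harmonic measure of the arc is $O(|\im z^2|)$ near
 $0$, and therefore
 \begin{gather*}
  |I(z)|\leq C\|u\|\,e^{C\mu|\re z||\im z|},\qquad
  |z|\leq\epsilon/2,\quad\im z\leq0.
 \end{gather*}
 Let $\tau\geq\tau_0>0$. Choose $\epsilon'\leq\epsilon/4$ with
 $C\epsilon'\leq\tau_0/2$, and let $|t'|\leq\epsilon'/2$. In
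 \begin{gather*}
  \int_{-\epsilon'}^{\epsilon'}e^{-\I\mu\tau z-\mu(z-t')^2}I(z)\,dz
 \end{gather*}
 we replace the interval by the other three sides of a thin rectangle below it.
 The integrand is exponentially small on the horizontal side because of the
 first factor, and on the vertical sides because of the Gaussian. The integral
 is thus $O(e^{-c\mu})\|u\|$. By (\ref{I}) the same holds for the transform (d)
 of the components of $\sqrt{\det h_t}\,u$, cut off away from the origin.

 Now let $F$ be a cut off Gaussian wave packet at any point $p'$, with any
 frequency $\mu\xi'$. Then $\|u\|$ grows at most polynomially in $\mu$. Hence
 $\WF(\Lambda)$ contains no point with $p\in\Sigma$ and $\xi(\nu)>0$. The kernel
 is a solution in $p$, and every null geodesic meets $\Sigma$. So (H) follows
 from (c).
\end{proof}

\subsection{Gauge transformations}

On $\Omega^+$ the condition $\varpi Kw|_\Sigma=\phi$ reads
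$\I\partial_sw+Bw=\phi$. By (\ref{green1}), the weak form of this boundary value
problem for a solution $w$ is
\begin{gather}\label{obl}
 Q(v,w)+\I\int_\Sigma\langle v,Bw\rangle=\I\int_\Sigma\langle v,\phi\rangle
 \qquad\textrm{for all }v.
\end{gather}
Since $B_0$ is symmetric, it does not contribute to the real part of the left
side when $v=w$. For the same reason $\mp\I|\eta|$ plus the symbol of $B_0$ is
invertible, so the problem and its adjoint satisfy the complementing condition.

\begin{lem}\label{change}
 Let $u$ and $w$ be solutions on $\Omega^+$ in $V_1$ and $V_0$. Put $u'=u-Kw$
 and $a=u+u'$. For real $\zeta\in\co(\Sigma)$,
 \begin{gather*}
  q(\zeta\rho^+u,\rho^+u)=q(\zeta\rho^+u',\rho^+u')
  +2\re q(\zeta\rho^+w,\rho^+K^+u)+R_\zeta.
 \end{gather*}
 With $m_\zeta=d\zeta\otimes w+w\otimes d\zeta$, the remainder satisfies
 \begin{gather*}
  |R_\zeta|\leq\Big|\int_\Sigma\langle\J m_\zeta,\partial_sa\rangle\Big|
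  +C\int_\Sigma\big(|d\zeta||\nabla w|
  +(|\nabla d\zeta|+|\mathrm{II}||d\zeta|)|w|\big)|a|.
 \end{gather*}
 Here $\nabla$ on $\Sigma$ is the connection of $ds^2+h$, and $C$ depends only
 on $n$.
\end{lem}
\begin{proof}
 The difference of the first two terms is
 $\re q(\zeta K_\Sigma\rho^+w,\rho^+a)$. We commute $\zeta$ past $K_\Sigma$, move
 $K_\Sigma$ to the other side and use $K^+a=2K^+u$. The first component of
 $(K_\Sigma\zeta-\zeta K_\Sigma)\rho^+w$ is $m_\zeta$. The second component of
 $K_\Sigma\omega$ has order two in $\omega_0$ and order one in $\omega_1$. Its
 leading coefficients are constant in orthonormal frames and the next ones are
 linear in $\mathrm{II}$. This gives the second integral.
\end{proof}

\section{Analytic Hadamard states}

We first construct a Euclidean domain whose width shrinks so fast at infinity
that all estimates are uniform. Fix a small $\epsilon>0$. At $x\in\Sigma$ take
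normal coordinates and a radially parallel orthonormal frame for $h$. Magnify the
coordinates and $s$ by a factor $1/d$, and multiply an operator of order $k$ by
$d^k$. As $d\to0$, the metric, the connection and all our operators converge on
the ball of radius $4$ to those of Minkowski space with a flat slice, locally
uniformly in $x$. So there is a continuous function $0<\delta_0\leq1$ such that
for $d\leq\delta_0(x)$ this ball is relatively compact and the coefficients are
within $\epsilon$ of their limits in $C^4$. Choose a smooth function $\delta$
with
\begin{gather*}
 0<\delta\leq\delta_0,\qquad|d\delta|\leq\epsilon,
\end{gather*}
for example by smoothing
$\frac12\inf_{x'}(\delta_0(x')+\epsilon\,\mathrm{dist}(x,x'))$. Local elliptic
and trace estimates on balls of radius comparable to $\delta$ then have uniform
constants after scaling. We can sum them over a cover with bounded overlap.
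Partial sums of a subordinate partition of unity give functions
$\zeta_k\in\co(\Sigma)$ with $|\nabla^j\zeta_k|\leq C\delta^{-j}$ for $j\leq2$.

Let $\Omega=\{|s|<\delta(x)\}$, with the metric $ds^2+h$, its connection and the
$\J$-inner product, so that $v^*=\J\bar v$. Integration in $s$ gives
\begin{gather*}
 \int_{\Omega^\pm}\delta^{-2}|v|^2+\int_\Sigma\delta^{-1}|v|^2
 \leq2\|\partial_sv\|^2,\qquad v\in\E^\pm.
\end{gather*}
It follows that for $k\in\{-1,0,1\}$
\begin{gather}\label{coer}
 \Big|Q^\pm(\delta^{-k}v,\delta^ku)
 -\int_{\Omega^\pm}\langle\nabla v,\nabla u\rangle\Big|
 \leq C\epsilon\|\nabla v\|\|\nabla u\|.
\end{gather}
For small $\epsilon$, $\Omega$ is therefore a Euclidean domain, and
$\beta^++\beta^-$ identifies $\delta^{-k}\E$ with the dual of $\delta^k\E$. In
particular the section $u_0$ in (\ref{T}) lies in $\delta\E$.

The boundary term
\begin{gather}\label{bdry}
 \int_\Sigma\langle v,B_0w\rangle=-\int_{\Omega^+}
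 \langle\partial_sv,B_0w\rangle+\langle B_0v,\partial_sw\rangle
\end{gather}
is bounded on $\E^+$, and $\delta^{-1}B\delta-B_0$ is an endomorphism of size
$O(\epsilon/\delta)$. By (\ref{coer}), the left side of (\ref{obl}) becomes a
bounded coercive form on $\E^+$ if we replace $(v,w)$ by
$(\delta^{-1}v,\delta w)$. Hence for each $f\in\C_1$ there is a solution
$w_f\in\delta\E^+$, depending linearly and continuously on $f$, with
\begin{gather*}
 \varpi Kw_f=\varpi\T f\qquad\textrm{at }s=+0.
\end{gather*}
Let $\Omega'=\{|s|<\frac34\delta\}$. The local $H^2$ estimates give
\begin{gather}\label{H2}
 \delta^{-2}w_f,\ \delta^{-1}\nabla w_f,\ \nabla^2w_f\in L^2(\Omega'\cap\Omega^+).
\end{gather}
We extend $w_f$ by zero to $\Omega^-$. All errors will be measured in the $L^2$
norm $\|\cdot\|_*$ of the region $\frac14\delta<|s|<\frac34\delta$, which stays
away from $\Sigma$.

\begin{lem}\label{anal}
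 The seminorms $b_1(f)=\|\delta^{-1}\T f\|_*$ and
 $b_2(f)=\|\delta^{-2}w_f\|_*$ on $\C_1$, and
 $b_0(\omega)=\|\delta^{-2}\T\omega\|_*$ on $\C_0$, are analytic.
\end{lem}
\begin{proof}
 Let $l$ be a continuous functional on $\delta^k\E$, $k\in\{0,1\}$, which near
 $\Sigma$ has the form $l(v)=\int_\Sigma[z,v]$ with $z$ analytic, possibly zero.
 Let $e\in\delta^{-k}\E$ solve $De=l$. Let $e'$ be the analytic solution near
 $\Sigma$ with $e'=0$ and $\partial_se'=z$ on $\Sigma$. Then $e+1_+e'$ is a
 solution near $\Sigma$, so $\rho^+e$ is analytic. In the notation of (\ref{T}),
 \begin{gather*}
  l(u_0)=\int_{\Omega^+}[e,D\phi]\,d\mathrm v=-\I\sigma(\rho^+e,f).
 \end{gather*}
 So $l(u_0)$ is given by an analytic section. The case $z=0$ proves the claim for
 $b_0$ and $b_1$.

 For $b_2$, consider $\int\langle\gamma,w_f\rangle$, where $\delta^2\gamma\in L^2$
 is supported in the region above. Let $y\in\delta^{-1}\E^+$ solve the adjoint of
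 (\ref{obl}) with source $\gamma$. Then
 \begin{gather*}
  \int\langle\gamma,w_f\rangle=\I\int_\Sigma\langle y,\varpi(f_0-u_0)\rangle.
 \end{gather*}
 Near $\Sigma$ the adjoint problem is homogeneous and has analytic coefficients,
 since $\delta$ does not occur in (\ref{obl}). By (a), $y|_\Sigma$ is analytic.
 Also $\delta^{1/2}y\in L^2(\Sigma)$. So the term with $u_0$ has the form just
 treated, with $k=0$.
\end{proof}

\begin{pro}\label{errors}
 For $f\in Z$ and $\omega\in\C_0$,
 \begin{gather*}
  |\lambda_\Omega(K_\Sigma\omega,f)|\leq Cb_0(\omega)b_1(f),\qquad
  \lambda_\Omega(f,f)\geq-C\big(b_1(f)^2+b_2(f)^2\big).
 \end{gather*}
\end{pro}
\begin{proof}
 Let $u=\T f$. Then $v=K^+u$ is a square integrable solution on all of $\Omega$,
 so $\delta\nabla v\in L^2(\Omega')$. Let $\chi$ be a smooth function of
 $s/\delta$, equal to $1$ for $|s|\leq\delta/3$ and to $0$ for
 $|s|\geq\delta/2$. For a solution $w\in\delta\E^\pm$ we apply (\ref{green2}) to
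 $\Theta w$ and $v$ on $\Omega^\mp$, with $\varphi=\chi\zeta_k$. The terms with
 $d\zeta_k$ tend to zero by dominated convergence. The terms with $d\chi$ are
 bounded by interior estimates. We get
 \begin{gather}\label{cross}
  \big|\lim_kq(\zeta_k\rho^\pm w,\rho^+v)\big|\leq C\|\delta^{-2}w\|_*\,b_1(f).
 \end{gather}
 Now $\lambda_\Omega(K_\Sigma\omega,f)=q(\omega,\rho^+v)$ and
 $\omega=\rho^+\T\omega-\rho^-\T\omega$. This proves the first inequality.

 For the second we use Lemma \ref{change} with $w=w_f$ and $\zeta=\zeta_k$. By
 (\ref{H2}), $\nabla a$ and $a/\delta$ are square integrable on
 $\Omega'\cap\Omega^+$, and $\chi m_{\zeta_k}\to0$ in $\E^+$. The first term in
 the bound for $R_{\zeta_k}$ is $|Q(\chi\J m_{\zeta_k},a)|$, so it tends to zero.
 The integrand of the second term tends to zero pointwise and is dominated by
 $C\delta^{-1}(|\nabla w|+|w|/\delta)|a|$. This function is integrable on
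 $\Sigma$ by (\ref{H2}) and the trace estimate. So $R_{\zeta_k}\to0$, and
 (\ref{repr}) and (\ref{cross}) give
 \begin{gather*}
  \lambda_\Omega(f,f)\geq\fq(u',u')-Cb_1(f)b_2(f).
 \end{gather*}
 By the choice of $w_f$ we have $\J u'=u'$ on $\Sigma$. From (\ref{fq}) and
 (\ref{green1}) we conclude that $\fq(u',u')=2\re Q(\chi^2u',u')$. This differs
 from $2\re Q(\chi u',\chi u')\geq0$ by terms containing $d\chi$. By interior
 estimates they are at most $C(b_1(f)^2+b_2(f)^2)$.
\end{proof}

The first error depends on the gauge parameter $\omega$. We need a bound in
terms of $K_\Sigma\omega$.

\begin{lem}\label{lift}
 For each analytic seminorm $b$ on $\C_0$ there is an analytic seminorm $b'$ on
 $\C_1$ such that for all $\omega\in\C_0$
 \begin{gather*}
  \inf\{b(\omega')\;;\;\omega'\in\C_0,\ K_\Sigma\omega'=K_\Sigma\omega\}
  \leq b'(K_\Sigma\omega).
 \end{gather*}
\end{lem}
\begin{proof}
 By (\ref{S}), $S$ equals $L\oplus1$ up to invertible triangular differential
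 operators with analytic coefficients. So $\mathcal F=\C_0\cap\ker S$ consists of
 analytic sections. It is zero if $\Sigma$ is not compact, and finite dimensional
 otherwise. The transpose $S^t$ maps the smooth sections onto the annihilator of
 $\mathcal F$, by (b) in the first case and by Fredholm theory in the second. The
 same is true for sections with values in a Hilbert space, because completed
 tensor products preserve surjections of nuclear Fr\'echet spaces (\cite{Tr},
 Ch.~43, 44 and 50).

 Let $z$ be the $L^2$-orthogonal projection onto $\mathcal F$, and write
 $b=\|\Psi\,\cdot\,\|$. The map $\Psi(1-z)$ is given by an analytic section which
 annihilates $\mathcal F$. We write this section as $S^tY$. By (a), $Y$ is weakly
 analytic. Since $S=\varpi K_\Sigma$, we have shown that for every analytic $b$
 \begin{gather}\label{fac}
  b((1-z)\omega)=\tilde b(K_\Sigma\omega)
 \end{gather}
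 with an analytic seminorm $\tilde b$.

 It remains to treat $z\omega$. Let $e(f)$ be the $L^2$ norm of the orthogonal
 projection of $f$ onto $K_\Sigma\mathcal F$. This is an analytic seminorm. In
 finite dimensions we can find $\omega''\in\mathcal F$ with
 $K_\Sigma\omega''=K_\Sigma z\omega$ and
 \begin{gather*}
  b(\omega'')\leq Ce(K_\Sigma z\omega)
  \leq Ce(K_\Sigma\omega)+Ce(K_\Sigma(1-z)\omega).
 \end{gather*}
 Now apply (\ref{fac}) to $e\circ K_\Sigma$, and take
 $\omega'=(1-z)\omega+\omega''$.
\end{proof}

\begin{theorem}\label{local}
 Linearized gravity has an analytic Hadamard state on every connected real
 analytic globally hyperbolic Einstein spacetime of dimension $n\geq3$.
\end{theorem}
\begin{proof}
 By Proposition \ref{errors} and Lemmas \ref{anal} and \ref{lift}, there is a
 conjugation invariant analytic seminorm $b$ with
 \begin{gather*}
  |\lambda_\Omega(f,k)|\leq b(f)b(k),\qquad\lambda_\Omega(f,f)\geq-b(f)^2
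  \qquad(f\in Z,\ k\in N).
 \end{gather*}
 We pass to the Hilbert space obtained from $\C_1$ and $b$, with scalar product
 $\langle\cdot,\cdot\rangle_b$. Let $\Pi$ be the orthogonal projection onto the
 closure of $N$. There is a unique contraction $A=A\Pi$, with range in the closure
 of $Z$, such that $\lambda_\Omega(f,k)=\langle f,Ak\rangle_b$ for $f\in Z$ and
 $k\in N$. Since $N\subset Z$, the operator $\Pi A$ is selfadjoint. So
 $A'=A+A^*-\Pi A$ is selfadjoint, agrees with $A$ on $N$, and has norm at most
 $3$. The form $\lambda'=\lambda_\Omega-\langle\cdot,A'\cdot\rangle_b$ satisfies
 (G). For $f\in Z$ and every $k\in N$ we therefore have
 \begin{gather*}
  \lambda'(f,f)=\lambda'(f+k,f+k)\geq-4b(f+k)^2.
 \end{gather*}
 Taking the best $k$ shows that
 \begin{gather*}
  \lambda=\lambda'+4\langle\cdot,(1-\Pi)\cdot\rangle_b
 \end{gather*}
 satisfies (P) as well as (G).

 The form $q$ vanishes on $Z\times N$. Hence (C) for $\lambda_\Omega$ gives
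 $\lambda_\Omega(\bar f,\bar k)=\overline{\lambda_\Omega(f,k)}$ there. So $A$
 commutes with complex conjugation, as does $\Pi$, and $\lambda$ satisfies (C).
 Condition (H) follows from Proposition \ref{had} and Lemma \ref{harmless}.
\end{proof}

\section{The Schwarzschild black hole}

We normalize the mass to $m=\frac12$. The Kruskal spacetime is
$\{T^2-X^2<1\}\times S^2$ with
\begin{gather*}
 g=\frac{4e^{-r}}r(-dT^2+dX^2)+r^2g_{S^2},\qquad X^2-T^2=(r-1)e^r.
\end{gather*}
The Cauchy surface $\Sigma=\{T=0\}$ is totally geodesic. The Killing field
$\Xi=\frac12(X\partial_T+T\partial_X)$ generates the time translations of the
exterior $X>|T|$. Pulling back solutions by its flow defines a group $\alpha_t$
on $\C_j$, which preserves $q$, $Z$ and $N$. Its generator is $-\I H$, where $H$
is the differential operator by which $\I\mathcal L_\Xi$ acts on Cauchy data. The
operator $H$ is symmetric for $q$.

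The substitution $T=-\I Y$ gives the complete Ricci flat manifold
$\Omega=\rz^2\times S^2$ with the metric
\begin{gather*}
 y\,d\tau^2+y^{-1}dr^2+r^2g_{S^2},\qquad y=1-\frac1r,\qquad
 \tau=2\arg(X+\I Y).
\end{gather*}
Here $\tau$ has period $4\pi$, $\Omega^+=\{0<\tau<2\pi\}$ and
$\Xi=\I\partial_\tau$. We use the Levi-Civita connection and the usual hermitian
metrics on complex tensors, with a factor $\frac12$ on $V_1$. As $n=4$, these
restrict on $\Sigma$ to the $\J$-inner products. The form $Q$ is now hermitian.
On $V_0$ it is $\int|\nabla w|^2$, and on $V_1$ it is
\begin{gather*}
 Q(u,u)=\int_{\Omega^+}|\nabla u|^2-2\langle u,\mathring Ru\rangle.
\end{gather*}
Let $e_0=y^{-1/2}\partial_\tau$, $e_1=y^{1/2}\partial_r$, $e_2,e_3$ be an
orthonormal frame. Since $r^2y\geq(r-1)^2$, Hardy's inequality along the radial
rays gives
\begin{gather}\label{hardy}
 \int_{\Omega^\pm}r^{-2}|u|^2\leq4\int_{\Omega^\pm}|\nabla_1u|^2.
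\end{gather}
So $\E^\pm$ consists of the sections with $\nabla u,\,u/r\in L^2$, and we can
take $\zeta_k=\zeta(r/k)$ for a fixed cutoff function $\zeta$.

We decompose all sections under $\SO(3)$, and write $\ell$ for the angular
momentum. The form $Q$ is not coercive on all tensors. It has a negative mode
with $\ell=0$ \cite{GPY}, and zero modes with $\ell=1$ which come from
translations. For the other modes we have a simple argument.

\begin{pro}\label{stable}
 On sections with $\ell\geq2$, the manifold $\Omega$ is a Euclidean domain.
\end{pro}
\begin{proof}
 We claim that on each sphere of constant $\tau$ and $r>1$
 \begin{gather}\label{sphere}
  \int_{S^2}|\nabla_2u|^2+|\nabla_3u|^2-2\langle u,\mathring Ru\rangle\geq0.
 \end{gather}
 Assume this. The sectional curvatures are $r^{-3}$ for the planes $01$ and $23$,
 and $-\frac12r^{-3}$ for the other coordinate planes. Hence
 $2\mathring R\leq4r^{-3}$, and (\ref{hardy}) gives
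 $\|\nabla u\|^2\leq17Q(u,u)$, which proves the proposition.

 To prove (\ref{sphere}) we may take $u$ real and $\ell$ fixed. With
 $A,B\in\{2,3\}$ write
 \begin{gather*}
  u_{00}=\tfrac{c+a}2-b,\qquad u_{11}=\tfrac{c+a}2+b,\qquad u_{01}=e,\\
  u_{0A}=p_A,\qquad u_{1A}=v_A,\qquad u_{AB}=k_{AB}+\tfrac{c-a}2\delta_{AB},
 \end{gather*}
 where $k$ is traceless, and put $d=a+b$. The curvature term is
 \begin{gather*}
  2r^2u^{ij}(\mathring Ru)_{ij}
  =(1-y)\big(4a^2-4b^2-4e^2+2|p|^2+2|v|^2-2|k|^2\big).
 \end{gather*}
 Let $\hat\nabla$ be the connection of the unit sphere. The components of
 $r\nabla_Cu$ with indices $00$, $01$, $11$, $0A$, $1A$ and $AB$ are
 \begin{gather*}
  \hat\nabla_Cu_{00},\qquad\hat\nabla_Ce-\sqrt y\,p_C,\qquad
  \hat\nabla_Cu_{11}-2\sqrt y\,v_C,\qquad
  \hat\nabla_Cp_A+\sqrt y\,e\,\delta_{CA},\\
  \hat\nabla_Cv_A+\sqrt y\,(d\,\delta_{CA}-k_{CA}),\qquad
  \hat\nabla_Cu_{AB}+\sqrt y\,(\delta_{CA}v_B+\delta_{CB}v_A).
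 \end{gather*}
 Let $E=\ell(\ell+1)\geq6$. The operator $\hat\nabla^*\hat\nabla$ equals $E$ on
 functions, $E-1$ on one-forms and $E-4$ on traceless symmetric tensors. We expand
 and integrate by parts. In $L^2(S^2)$ norms, the left side of (\ref{sphere}) is
 then a positive multiple of $E\|c\|^2+2I_1+I_2$, where
 \begin{align*}
  I_1={}&(E+2)\|e\|^2+(E-2+2y)\|p\|^2-4\sqrt y\,\langle\hat\nabla e,p\rangle,\\
  I_2={}&(E-4+4y)\|a\|^2+(2E+4-4y)\|b\|^2+4y\|d\|^2\\
  &+(2E-4+12y)\|v\|^2+(E-2)\|k\|^2
   -8\sqrt y\,\langle\hat\nabla d,v\rangle-8\sqrt y\,\langle\hat\nabla v,k\rangle.
 \end{align*}
 We have $I_1\geq0$, because
 $(E+2)(E-2+2y)-4yE=(E-2)(E+2-2y)>0$.

 The traceless symmetric part of $\hat\nabla v$ has squared norm
 $\frac12(E-2)\|v\|^2$. Therefore
 \begin{align*}
  8\sqrt y\,\langle\hat\nabla v,k\rangle&\leq(E-2)\|k\|^2+8y\|v\|^2,\\
  8\sqrt y\,\langle\hat\nabla d,v\rangle
  &\leq(2E-4+4y)\|v\|^2+\frac{8yE}{E-2+2y}\|d\|^2.
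 \end{align*}
 Since $d=a+b$, the Cauchy--Schwarz inequality gives $I_2\geq0$ provided that
 \begin{gather*}
  \frac{4y(E+2-2y)}{E-2+2y}
  \Big(\frac1{E-4+4y}+\frac1{2E+4-4y}\Big)\leq1.
 \end{gather*}
 The left side decreases with $E$. For $E=6$ it equals $9y/((2+y)(1+2y))$, and
 $(2+y)(1+2y)-9y=2(1-y)^2\geq0$.
\end{proof}

So $\lambda_\Omega$ is defined on data with $\ell\geq2$. Let $\mathcal S$ be the
space of solutions $u\in\E^+$ in $V_1$ with $\ell\geq2$ and $K^+u=0$. We extend
$\J$ from $\Sigma$ to a rotation invariant endomorphism $\hat\J$ over $\Omega$,
using the reflection of $e_0$ for $r\geq2$. Then $\nabla\hat\J=O(r^{-2})$, so
$\hat\J$ is bounded on $\E^+$. By (\ref{fq}) and (\ref{green1}),
$\fq(u,u)=2\re Q(\hat\J u,u)$ is a bounded form on $\mathcal S$. The next result
is reflection positivity for gravitons.

\begin{pro}\label{pos}
 The form $\fq$ is non-negative on $\mathcal S$. If $f\in Z$ has $\ell\geq2$, then
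 $K^+\T f=0$. Consequently $\lambda_\Omega$ satisfies (G) and (P) on data with
 $\ell\geq2$.
\end{pro}
\begin{proof}
 {\bf The gauge problem.} Here $B=B_0$. We check that
 $\int_\Sigma\langle v,B_0w\rangle$ is bounded on $\E^+$. If $v$ or $w$ is
 supported in a fixed compact set, this follows from the trace theorem. Suppose
 that both are supported in $r\geq2$. Define $B_0$ on each slice
 $\tau=\mathrm{const}$ using the normal $e_0$, and let $I(\tau)$ be the integral
 of $\langle v,B_0w\rangle$ over this slice. The inner normal of $\Omega^+$ is
 $e_0$ at $\tau=0$ and $-e_0$ at $\tau=2\pi$, and reversing the normal changes the
 sign of $B_0$. So the boundary term is $I(0)-I(2\pi)$. As in (\ref{bdry}), this
 is an integral over $\Omega^+$ of products of first derivatives, up to terms
 which are controlled by (\ref{hardy}).

 Hence (\ref{obl}) has a unique solution $w\in\E^+$ for each $\phi\in\co(\Sigma)$.
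 On unit balls far out there are adapted frames in which the connection
 coefficients and their derivatives are $O(1/r)$. We apply the local $H^2$
 estimate to $w$ minus its mean value in such a frame. Together with
 (\ref{hardy}) this gives $\nabla^2w\in L^2$. So $Kw\in\mathcal S$ if $\phi$ has
 $\ell\geq2$.

 For $u\in\mathcal S$ and such a $w$ we use Lemma \ref{change}. We have
 $m_{\zeta_k}\to0$ in $\E^+$. The sections $\nabla w$, $w/r$ and $a/r$ are in
 $H^1(\Omega^+)$, so their traces are in $L^2(\Sigma)$. Since
 $|\nabla^j\zeta_k|\leq Cr^{-j}$, both terms in the bound for $R_{\zeta_k}$ tend to
 zero. Thus $\fq(u,u)=\fq(u',u')$ for $u'=u-Kw$.

 {\bf Positivity.} Take $\phi=\zeta_j\varpi u|_\Sigma$, and put
 $z_j=\frac12(1-\zeta_j)(1-\hat\J)u$. On $\Sigma$ we have
 $\varpi u'=(1-\zeta_j)\varpi u$, and therefore $\J u'=u'-2z_j$. By (\ref{fq}),
 (\ref{green1}) and Proposition \ref{stable},
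 \begin{align*}
  \fq(u,u)&=2\re Q(u'-2z_j,u')\\
  &=2Q(u'-z_j,u'-z_j)-2Q(z_j,z_j)\geq-2Q(z_j,z_j).
 \end{align*}
 As $j\to\infty$ we have $z_j\to0$ in $\E^+$. So $\fq(u,u)\geq0$.

 {\bf Gauge invariance.} For $f\in Z$, the one-form $v=K^+\T f$ is a square
 integrable solution of $\nabla^*\nabla v=0$ on $\Omega$. Since $\Omega$ is
 complete, $v$ is parallel, and since the volume is infinite, $v=0$. Hence
 $\lambda_\Omega(K_\Sigma\omega,f)=q(\omega,\rho^+v)=0$. Finally (P) follows from
 (\ref{repr}).
\end{proof}

It is classical that the modes $\ell\leq1$ do not radiate \cite{RW,Ze}. We need
this on the whole of $\Sigma$, and the same gauge gives a short proof.

\begin{lem}\label{low}
 If $f\in Z$ has $\ell\leq1$, then $q(f,Z)=0$ and $Hf\in N$.
\end{lem}
\begin{proof}
 On sections with $\ell\leq1$, the operator $L$ is an ordinary differential
 operator in $X$ with invertible leading coefficient. By (\ref{S}) we can solve
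 $S\omega=\varpi f$ with $\omega=0$ for $X\ll0$. Let $u$ be the Lorentzian solution
 with data $f-K_\Sigma\omega$. It satisfies $K^+u=0$ and the linearized Einstein
 equations, and $\varpi u=\varpi\nabla_\nu u=0$ on $\Sigma$. Its data are
 determined by the restrictions $\gamma$ and $\dot\gamma$ of $u$ and $\nabla_\nu u$
 to $T\Sigma$. On the totally geodesic surface $\Sigma$, the condition $K^+u=0$
 and the linearized constraint equations become
 \begin{gather*}
  \mathrm{div}_h\gamma=0,\qquad\mathrm{tr}_h\dot\gamma=0,\qquad
  \Delta_h\mathrm{tr}_h\gamma+\mathrm{Ric}_h^{ij}\gamma_{ij}=0,\qquad
  \mathrm{div}_h\dot\gamma=0,
 \end{gather*}
 where $\Delta_h=\mathrm{div}_h\,\mathrm{grad}_h$. There are no traceless symmetric
 tensors on $S^2$ with $\ell\leq1$. So $\gamma$ is determined by
 $\gamma(\partial_X,\cdot)$ and its trace, and the same holds for $\dot\gamma$. The
 equations therefore form a regular homogeneous system of first order ordinary
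 differential equations for $\gamma(\partial_X,\cdot)$,
 $\dot\gamma(\partial_X,\cdot)$, $\mathrm{tr}_h\gamma$ and
 $\partial_X\mathrm{tr}_h\gamma$. Its solution vanishes for $X\ll0$, and hence
 everywhere.

 Thus $f=K_\Sigma\omega$, which gives $q(f,Z)=0$. For $X\gg0$, $\omega$ consists of
 the data of a local Killing field. The local Killing fields of the Schwarzschild
 metric are combinations of $\Xi$ and the rotations, and these commute with $\Xi$.
 So $H\omega$ has compact support, and $Hf=K_\Sigma H\omega\in N$.
\end{proof}

\begin{theorem}\label{hh}
 Linearized gravity on the Kruskal spacetime of mass $m$ has an analytic Hadamard
 state $\lambda$ whose restriction to $Z$ is invariant under the Killing flow and
 the rotations. On the observables of the exterior region it is a KMS state at the
 inverse temperature $8\pi m$. That is, for $f,f'\in Z$ supported in $X>0$, the
 function $t\mapsto\lambda(f,\alpha_tf')$ has a bounded continuous extension to
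 the strip $-8\pi m\leq\im t\leq0$ which is holomorphic inside and takes the value
 $\lambda(\alpha_t\bar f',\bar f)$ at $t-8\pi m\I$.
\end{theorem}
\begin{proof}
 By scaling we may keep $m=\frac12$. Take a state from Theorem \ref{local}, average
 it over $\SO(3)$ and restrict it to $\ell\leq1$. Let $\lambda$ be the direct sum
 of this form and of $\lambda_\Omega$ on $\ell\geq2$. Averaging and projecting
 amount to integrating rotated kernels against analytic functions on a compact
 group. This preserves (H) (\cite{Ho}, Sect.~8.5). By Propositions \ref{cald},
 \ref{had} and \ref{pos}, $\lambda$ is a rotation invariant analytic Hadamard
 state.

 For $f,f'\in Z$ with $\ell\leq1$, Lemma \ref{low} together with (G) and (C) shows
 that $\lambda(f,\alpha_tf')$ is constant and equal to
 $\lambda(\alpha_t\bar f',\bar f)$. It remains to consider $\ell\geq2$.

 {\bf Invariance.} The flow of $\partial_\tau$ acts unitarily on $\E$ and commutes
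 with $D$. Hence the Lie derivative $\partial_\tau u_0$ of the section in (\ref{T})
 lies in $\E$. On solutions $H\rho^\pm=-\rho^\pm\partial_\tau$, so uniqueness gives
 $\T Hf=-\partial_\tau\T f$. Thus $H$ commutes with $\rho^+\T$ and is symmetric for
 $\lambda$, and $\alpha_t$ preserves $\lambda$.

 {\bf The KMS condition.} Let $\mathfrak h$ be the Hilbert space obtained from
 $\lambda$ and the data in $Z$ with $\ell\geq2$. On it $\alpha_t=e^{-\I t\mathsf H}$
 with $\mathsf H$ selfadjoint. These data form a dense invariant subspace of the
 domain of $\mathsf H$, and hence a core.

 Let $f$ be supported in $X>0$, that is, at $\tau=0$. Then $\T f$ is a smooth
 solution away from the support of $f$. For $0\leq\vartheta\leq2\pi$ let
 $u_\vartheta$ be the restriction to $\Omega^+$ of its pullback under
 $\tau\mapsto\tau+\vartheta$. These sections form a bounded subset of
 $\mathcal S$. By (\ref{repr}) and the Cauchy--Schwarz inequality for $\fq$, there
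 is a bounded family $\psi_\vartheta\in\mathfrak h$ with
 \begin{gather*}
  \langle f',\psi_\vartheta\rangle_{\mathfrak h}=q(f',\rho^+u_\vartheta),\qquad
  \frac d{d\vartheta}\langle f',\psi_\vartheta\rangle_{\mathfrak h}
  =-\langle Hf',\psi_\vartheta\rangle_{\mathfrak h},\qquad\psi_0=f.
 \end{gather*}
 The integrated form of the differential equation extends from the core to all
 $f'$ in the domain of $\mathsf H$. We apply it on bounded spectral subspaces and
 find that $f$ is in the domain of $e^{-\vartheta\mathsf H}$, with
 $\psi_\vartheta=e^{-\vartheta\mathsf H}f$.

 The rotation by $\vartheta=2\pi$ is the continuation of the isometry
 $\iota(T,X)=(-T,-X)$. This isometry exchanges $\Omega^+$ and $\Omega^-$ and
 reverses the sign of $q$. So $\T\iota^*f=-\iota^*\T f$ and
 $\psi_{2\pi}=-\iota^*f$. With (\ref{conj}) we obtain
 \begin{gather*}
  \|e^{-2\pi\mathsf H}f\|^2_{\mathfrak h}=\lambda(\iota^*f,\iota^*f)
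  =q(f,\rho^-\T f)=\lambda(\bar f,\bar f).
 \end{gather*}
 The group $\alpha_t$ preserves the data supported in $X>0$. By the spectral
 theorem $\langle f,e^{-\I t\mathsf H}f'\rangle_{\mathfrak h}$ extends to the strip
 $-4\pi\leq\im t\leq0$, and polarization of the last identity gives the required
 boundary value.
\end{proof}

\section{Outlook}

We have proved existence, but not uniqueness or purity. The state of Theorem
\ref{hh} is canonical for $\ell\geq2$. By Lemma \ref{low} the remaining
observables are conserved and central, and their variances depend on the choices
made in section 5. It would be interesting to know whether this is the only
freedom among invariant quasifree Hadamard states, as the theorem of Kay and Wald
suggests.

Apart from the low modes, the black hole entered mainly through the stability
estimate of Proposition \ref{stable} and through its behaviour at infinity. We
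expect the argument to apply to other static vacuum black holes wherever their
Euclidean action is stable. For Yang--Mills fields the negative eigenspace of the
fundamental symmetry is the normal component of the potential, and (\ref{obl})
becomes a Neumann problem. This suggests an analogue of Theorem \ref{local} for
gravity coupled to gauge fields.

\end{document}
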